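\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{algorithm}[theorem]{Algorithm}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}

\title{A Near-Quintic Bound for Packing Directed Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Directed cycle packing, feedback vertex set, Younger's conjecture, Erd\H{o}s--P\'osa property, well-linked set, entropy, partial graph orientation, Baker--Norine rank.}

\begin{document}

\begin{abstract}
We prove that a digraph without $k$ disjoint directed cycles can be made acyclic by deleting $k^{5+o(1)}$ vertices. This gives a short new proof of the theorem of Reed, Robertson, Seymour, and Thomas, for which the best previous bound was a polynomial of degree $20\,031\,569$. A random walk on the crossings of a family of cycles is used to construct a long and wide cycle of well-linked sets with almost no loss. We then extract disjoint cycles from this structure by sorting tokens. The same bound holds for arc-disjoint cycles and feedback arc sets, and hence for the Baker--Norine rank of a partial orientation.
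\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Younger \cite{You} conjectured that the only obstruction to packing directed cycles is a small set of vertices meeting all of them. Given a digraph $G$, a \textit{feedback vertex set} is a set of vertices whose deletion leaves no directed cycle. We write $\tau(G)$ for the minimum size of such a set, and $\nu(G)$ for the maximum number of vertex-disjoint directed cycles. Clearly $\nu(G)\leq\tau(G)$. The conjecture was proved in 1996.

\begin{theorem}[Reed--Robertson--Seymour--Thomas \cite{RRST}]\label{rrst}
There is a function $f$ such that $\tau(G)\leq f(\nu(G))$ for every digraph $G$.
\end{theorem}

The same quantities occur in the divisor theory of Baker and Norine \cite{BN}. Backman \cite{Bac} described the rank of the divisor of a partial orientation as a distance to the acyclic partial orientations. He deduced from Theorem \ref{rrst} that a partial orientation of large rank has many edge-disjoint directed cycles, and he asked for another proof of Theorem \ref{rrst} along the lines of his paper.

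The function in \cite{RRST} is not elementary, whereas the lower bound of Alon recorded there has order $k\log k$. Hatzel, Kreutzer, Milani, and Muzi \cite{HKMM} lowered the upper bound to a tower of exponentials of height $8$. Recently, Campos, Ibiapina, Lopes, Nogueira, and Sau \cite{CILNS} gave a polynomial bound for the directed grid theorem, and deduced that $f$ can be taken to be a polynomial of degree $20\,031\,569$. Small exponents have been known only for relaxations and special classes. Masa\v{r}\'ik, Muzi, Pilipczuk, Rz\k{a}\.{z}ewski, and Sorge \cite{MMPRS} obtained $O(k^6)$ when each vertex may lie on two of the cycles, and $O(k^4)$ when it may lie on four. Galby, Sharma, and van der Steenhoven \cite{GSS} obtained $O(k^4)$ for arc-disjoint cycles in Eulerian digraphs. Our main result gives a small exponent for the original problem.

\begin{theorem}\label{main}
For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that every digraph $G$ satisfies
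\[\tau(G)\leq C_\varepsilon\,\nu(G)^{5+\varepsilon}.\]
\end{theorem}

In particular, this improves the half-integral bound of \cite{MMPRS}. The proof passes through \textit{rings}, which are a layered version of the cycles of well-linked sets of \cite{HKMM}, themselves descended from the path-of-sets systems of Chekuri and Chuzhoy \cite{CC}. A ring of width $w$ and length $t$ is a sequence of $t+1$ sets of $w$ vertices, each fully linked to the next, together with $w$ disjoint paths returning from the last set to the first. It is enough to treat digraphs with a feedback vertex set which is \textit{robust}, meaning that its large subsets cannot be separated by few vertices. Both notions are defined precisely in Section \ref{notation}.

\begin{theorem}\label{ringexists}
Fix $\eta>0$ and let $n$ be sufficiently large. If $G$ has a robust feedback vertex set of size $n$ and $kwt\leq n^{1-\eta}$, then either $G$ has $k$ disjoint cycles or some subdivision of $G$ contains a ring of width $w$ and length $t$.
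\end{theorem}

The nearly linear dependence on $k$, $w$, and $t$ is the main new ingredient. We obtain it from a random walk which travels along a cycle and then turns onto a cycle crossing it. As in the entropy method for random walks \cite{KV}, the walk gains little entropy at most time scales, and at those scales it can be rerouted with little congestion. The return paths are found by looking for a long backward jump, an idea which goes back to Kawarabayashi and Kreutzer \cite{KK}.

\begin{theorem}\label{ringcycles}
There is a constant $C$ such that, for $k\geq2$, a digraph containing a ring of width $10^6k^2$ and length at least $Ck^2\log^2k$ has $k$ disjoint cycles.
\end{theorem}

To prove this we regard a family of disjoint paths as a move of tokens, and we also allow moves to be reversed. If the tokens can be sorted quickly everywhere, a counting argument removes the reversals and realizes every permutation. Otherwise some part of the ring behaves like a planar grid, and we close up cycles with the Erd\H{o}s--Szekeres theorem as in \cite{RRST}. The counting argument is the averaging argument of Babai \cite{Bab}. Both it and the reading of linkages as permutation patterns, after Atkinson and Beals \cite{AB}, are already applied to this subject in \cite{CILNS}. Our sorting is a parallel form of pebble motion \cite{KMS}, and the alternative between many leaves and a long path comes from Leaf and Seymour \cite{LS}. No result of \cite{CILNS,HKMM,KK,RRST} is used in our proofs.

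We conclude by applying Theorem \ref{main} to feedback arc sets and the Baker--Norine rank. Although the argument supplies another proof of Theorem \ref{rrst}, it does not use divisor theory. We do not know whether the exponent $5$ can be lowered to $1$, and we make no claim about the directed grid theorem.

\section{Notation and terminology}\label{notation}

\textbf{Digraphs:} All digraphs are finite. Walks, paths, and cycles are directed, a single vertex counts as a path, and \textit{disjoint} means vertex-disjoint. For vertex sets $A$ and $B$ of equal size, a \textit{linkage} from $A$ to $B$ is a family of $|A|$ disjoint paths from $A$ to $B$. A vertex set $X$ is \textit{robust} if
\[\min(|A|,|B|)\leq2|Y|\]
whenever $A,B\subset X$ and $Y\subset V(G)$ meets every path from $A$ to $B$.

We say that $G$ is \textit{layered with base $X$} if there is a map $\lev:V(G)\to\{0,\dots,\Lambda-1\}$ with $\lev^{-1}(0)=X$ such that each arc raises $\lev$ by one modulo $\Lambda$. The fibers of $\lev$ are the \textit{levels}. In a layered digraph, a walk avoiding $X$ is a path which ascends through consecutive levels, and a cycle has equally many vertices on all levels. If $X$ is any feedback vertex set, then we obtain a layered digraph with base $X$ by ordering $G-X$ topologically and subdividing arcs. This affects neither $\nu$ nor the robustness of $X$.

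\textbf{Rings:} A \textit{ring of width $w$ and length $t$} in a layered digraph consists of sets $A_0,\dots,A_t$ of size $w$ on levels $0<l_0<\dots<l_t$, and a subdigraph $U$ containing them. We require that $U$ lies on the levels from $l_0$ to $l_t$, that it meets the two extreme levels exactly in $A_0$ and $A_t$, and that

$(i)$ $U$ contains a linkage from $A$ to $B$ for all $A\subset A_{j-1}$ and $B\subset A_j$ of equal size, and

$(ii)$ there is a \textit{return linkage} from $A_t$ to $A_0$ which meets $U$ only in its ends.

\noindent The part of $U$ on the levels from $l_{j-1}$ to $l_j$ is the $j$th \textit{window}. Linkages in successive windows can be concatenated.

\textbf{Tools:} We use Menger's theorem, the integral max-flow min-cut theorem, and the Erd\H{o}s--Szekeres theorem that a sequence of $u^2$ distinct numbers has a monotone subsequence of length $u$. We also use Hoeffding's inequality and basic facts about entropy: the chain rule, data processing, and the inequalities of Fano and Pinsker. We need two further results.

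\begin{theorem}[Seymour \cite{Sey}]\label{seymour}
Suppose that $G$ has a cycle. Let $\tau^*$ be the maximum total weight which can be placed on its cycles so that the cycles through each vertex have total weight at most one. Then $\tau(G)=O(\tau^*\log^2(2\tau^*))$.
\end{theorem}

Since a shortest cycle has at most $|V(G)|/\tau^*$ vertices, a digraph with at most $n$ vertices and $\tau\geq1$ has a cycle of length $O(n\log^2(2n)/\tau)$.

\begin{theorem}[Khandekar--Rao--Vazirani \cite{KRV}]\label{krv}
There is a constant $c>0$ with the following property. Let $V$ be a set of even size, and suppose that each partition of $V$ into equal halves is assigned a perfect matching between the halves. Then there is a list of $O(\log^2|V|)$ such partitions for which the union of the matchings, taken with multiplicity, has at least $c|S|$ edges leaving each $S$ with $|S|\leq|V|/2$.
\end{theorem}

\section{Robust sets and dense families of cycles}

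In this section we reduce to robust feedback vertex sets, and produce a family of cycles which overlap little at any one vertex but cross one another often. The arguments are variants of standard ones; compare \cite{RRST} for the first lemma and \cite{Lou} for the second.

\begin{lemma}\label{robust}
Let $\gamma\geq2$, and suppose that $G$ maximizes $\tau/\nu^\gamma$ among its induced subdigraphs which contain a cycle. Then every minimum feedback vertex set $X$ of $G$ is robust.
\end{lemma}

\begin{proof}
Let $Y$ meet all paths from $A\subset X$ to $B\subset X$. Let $R$ be the set reachable from $A\setminus Y$ in $G-Y$, and let $L=V(G)\setminus(R\cup Y)$. Each cycle of $G-Y$ lies in $R$ or in $L$, so
\[\tau(G)\leq|Y|+\tau(G[R])+\tau(G[L]).\]
Put $a=\tau(G[R])/\tau(G)$ and $b=\tau(G[L])/\tau(G)$. By maximality,
\[\sqrt a+\sqrt b\leq\frac{\nu(G[R])+\nu(G[L])}{\nu(G)}\leq1.\]
Hence $1-a-b\geq2\min(a,b)$, and one of $\tau(G[R])$ and $\tau(G[L])$ is at most $|Y|/2$. In the first case, the inequality $\tau(G[L])\leq|X\cap L|$ gives $|A|\leq|X\setminus L|\leq3|Y|/2$. In the second, we similarly get $|B|\leq|X\setminus R|\leq3|Y|/2$.
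\end{proof}

From here until the end of Section \ref{closing}, we assume that $G$ is layered with robust base $X$, that $n=|X|$ is sufficiently large, and that $G$ does not have $k$ disjoint cycles. We set
\[q=\lceil\log^7n\rceil.\]

\begin{lemma}\label{expander}
There is a digraph $\Gamma$ on $X$, each arc $xy$ of which is represented by a path of $G$ from $x$ to $y$ with no internal vertex in $X$, such that

$(i)$ each vertex of $G$ lies on $O(\log^2n)$ of these paths, and

$(ii)$ at least $c|S|$ arcs leave, and at least $c|S|$ arcs enter, each $S\subset X$ with $|S|\leq n/2$.
\end{lemma}

\begin{proof}
Let $V$ consist of two copies of each vertex of $X$, and let $(A,B)$ be a partition of $V$ into equal halves. Give each element of $A$ unit supply, each element of $B$ unit demand, and each vertex of $G$ capacity $4$. A cut has value $|A\setminus A'|+|B\setminus B'|+4|Y|$, where $Y$ meets all paths from $A'\subset A$ to $B'\subset B$. By robustness $4|Y|\geq\min(|A'|,|B'|)$, so this value is at least $n$. Thus $A$ can be matched to $B$ by paths which use each vertex at most four times.

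Apply Theorem \ref{krv} to these matchings. For each partition on the list take the paths from $A$ to $B$, together with a similar family from $B$ to $A$. Cut all of these paths at their vertices in $X$, and let the pieces be the arcs of $\Gamma$. Then $(i)$ holds and $\Gamma$ is Eulerian. At least $2c|S|$ of the uncut paths have exactly one end in $S$, and each contributes an arc between $S$ and its complement. This proves $(ii)$.
\end{proof}

\begin{lemma}\label{family}
There is a nonempty family $\cC$ of at most $n$ cycles of $G$, with repetition allowed, such that

$(i)$ each vertex lies on at most $q$ members,

$(ii)$ each member has at most $q/4$ vertices on each level, and

$(iii)$ each member meets at least $n/(qk)$ members, itself included.
\end{lemma}

\begin{proof}
Let $Z$ be a feedback vertex set of $\Gamma$, and order $X$ so that the arcs of $\Gamma-Z$ go forward. Every arc entering the first $\lfloor n/2\rfloor$ vertices has an end in $Z$. Hence $\tau(\Gamma)=\Omega(n/\log^2n)$. Repeatedly delete a shortest cycle from $\Gamma$. By Theorem \ref{seymour}, these cycles have length $O(\log^4n)$ as long as fewer than $\tau(\Gamma)/2$ vertices have been deleted. We obtain $n_0\geq n/q$ disjoint cycles of this length. Each represents a closed walk in $G$, inside which we choose a cycle. The resulting family satisfies $(i)$ and $(ii)$.

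As long as some remaining member meets fewer than $n_0/k$ remaining members, select it and remove all the members it meets. The selected cycles are disjoint, so this happens fewer than $k$ times. Let $\cC$ be what remains.
\end{proof}

We fix such a family $\cC$. The next lemma will supply the raw material for a return linkage.

\begin{lemma}\label{walks}
Let $F$ be a positive integer. Let each of $A$ and $B$ be a set of at least $q^5F$ vertices on a single nonzero level, all lying on members of $\cC$. Then there are $F$ walks from $A$ to $B$, each visiting $X$ at most $q$ times, such that no vertex lies on more than $q+1$ of them.
\end{lemma}

\begin{proof}
Let $|Y|<F$. At least $(q^4-q)F$ members of $\cC$ meet $A$ and avoid $Y$. They contain at least $(q^3-1)F$ vertices of $X$, each reachable from $A$ in $G-Y$ with at most $q/4$ visits to $X$. Delete the at most $qF$ arcs of $\Gamma$ whose paths meet $Y$. Every set $S$ with $(q^3-1)F\leq|S|\leq n/2$ still has $\Omega(|S|/\log^2n)$ out-neighbors outside $S$. Thus we reach more than half of $X$ after $O(\log^3n)$ further visits. The same argument applies backwards from $B$, so some walk from $A$ to $B$ avoids $Y$ and visits $X$ at most $q$ times.

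Now apply Menger's theorem to the digraph on $V(G)\times\{0,\dots,q\}$ in which the second coordinate counts the visits to $X$, and project the $F$ disjoint paths to $G$.
\end{proof}

\section{A random walk on crossings}

In this section we construct the forward part of a ring, at first in an approximate form.

\begin{definition}
A channel of width $w$ and length $t$ consists of levels $0<l_0<\dots<l_t$, with $w$ nodes on each. Each node is located at a vertex of its level which lies on a member of $\cC$, and several nodes may share a vertex. For $1\leq i\leq t$, at least $0.999w^2$ of the pairs formed by a node on level $l_{i-1}$ and a node on level $l_i$ are assigned a path in $G-X$ from the first to the second. These paths form the $i$th stage, and each vertex lies on at most $q^3w$ paths of any stage.
\end{definition}

\begin{theorem}\label{channel}
Fix $\eta>0$ and let $n$ be sufficiently large. If $w\geq\log^2n$ and $kwt\leq n^{1-\eta}$, then $G$ has a channel of width $w$ and length $t$.
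\end{theorem}

We begin with two elementary lemmas. The second says that a function which usually increases, at a typical scale, takes many values.

\begin{lemma}\label{threshold}
Let $\xi$ and $\zeta$ be independent random integers with finite support, and let $p=\Pr[\xi\geq\zeta]$. There is an integer $l$ such that $\Pr[\xi>l]\leq\sqrt p$ and $\Pr[\zeta\leq l]\leq\sqrt p$.
\end{lemma}

\begin{proof}
Take the least $l$ in the support of $\xi$ with $\Pr[\xi>l]\leq\sqrt p$. Then $\Pr[\xi\geq l]$ is positive and at least $\sqrt p$, while $\Pr[\xi\geq l]\Pr[\zeta\leq l]\leq p$.
\end{proof}

A \textit{random dyadic pair} $I<J$ in $\{0,\dots,2^m-1\}$ is chosen as follows. Pick a binary position $a\in\{0,\dots,m-1\}$ uniformly. Give $I$ and $J$ the same uniformly random digits above position $a$, the digits $0$ and $1$ respectively in position $a$, and independent uniformly random digits below.

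\begin{lemma}\label{manyvalues}
If $f:\{0,\dots,2^m-1\}\to\mathbb Z$ satisfies $\Pr[f(I)\geq f(J)]\leq\beta$, then $f$ takes at least $2^{m(1-2\beta^{1/4})}$ values.
\end{lemma}

\begin{proof}
Let $V$ be uniform on the domain. Condition on $a$ and on the digits above $a$, and let $p$ be the conditional probability that $f(I)\geq f(J)$. By Lemma \ref{threshold}, digit $a$ of $V$ can be guessed from $f(V)$ and the higher digits with error at most $\sqrt p$. By Fano's inequality, its conditional entropy is at most $2p^{1/4}$ bits. The chain rule and Jensen's inequality give $H(V\mid f(V))\leq2m\beta^{1/4}$ bits, so $f(V)$ has at least $m(1-2\beta^{1/4})$ bits of entropy.
\end{proof}

For the rest of the section we assume the hypotheses of Theorem \ref{channel}. Put
\[s=q^2w,\qquad L=\lceil\log^2n\rceil,\qquad\ell=2L^2,\qquad K=\log n,\]
and choose $m$ with $tn^{\eta/2}\leq2^m<2tn^{\eta/2}$. The notation $o(1)$ refers to $n\to\infty$ with $\eta$ fixed.

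A \textit{state} is an ordered pair $(C,C')$ of intersecting members of $\cC$, possibly equal. Locate $(C,C')$ and $(C',C)$ at one chosen common vertex of $C$ and $C'$. The number $N$ of states is at most $n^2$. For each $C$, order the states $(C,\cdot)$ cyclically along $C$, breaking ties arbitrarily. There are at least $n/(qk)\geq2s$ of them. They cut $C$ into subpaths, possibly trivial, which we call \textit{gaps}. At most $q$ of these states share a location, so a vertex of $C$ lies in at most $q+1$ gaps of $C$, and those gaps are consecutive.

To take a \textit{step} from $(C,C')$, choose $j$ uniformly from $\{s+1,\dots,2s\}$, travel along the next $j$ gaps of $C$ to a state $(C,C'')$, and switch to $(C'',C)$. Each step traverses at least one arc. The transition matrix $M$ is doubly stochastic. Let $(S_i)_{i\in\mathbb Z}$ be the stationary chain with uniform marginals, and write $S_i=(Z_i,Z_{i-1})$. Thus step $i$ leads from $S_i$ to $S_{i+1}$ along $Z_i$. Reversing time and switching coordinates gives the corresponding chain for the reverse digraph. We record four properties.

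$(a)$ Given the chain up to time $0$, for each $i\geq1$ the cycle $Z_i$ contains a given vertex with probability at most $q/s$. Indeed, given $S_{i-1}$, it is uniform on $s$ members of $\cC$.

$(b)$ For $i\geq2$ the entries of $M^i$ are at most $1/s^2$. For $i=2$ this is because $S_0$ and $S_2$ determine $S_1$, and the general case follows by double stochasticity.

$(c)$ A vertex of $C$ lies on a possible step from at most $2s+q\leq3s$ states $(C,\cdot)$. Hence step $0$ contains a given vertex with probability at most $3sq/N$, and meets $X$ with probability at most $3sq^2k/n$. In particular, any given $2^m\ell+L$ steps avoid $X$ with probability $1-o(1)$.

$(d)$ Let $H_r=H(S_r\mid S_0)$, so that $0=H_0\leq H_r\leq\log N$. The increments $H_r-H_{r-1}=I(S_1;S_r\mid S_0)$ are nonnegative, and they are nonincreasing by data processing. Thus for $a\leq r$,
\[I(S_1,\dots,S_a;S_r\mid S_0)=H_r-H_{r-a}\leq\frac ar\log N.\]

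By $(c)$, we have $\lev(S_2)<\lev(S_L)$ with probability $1-o(1)$. By $(d)$ and Pinsker's inequality, this remains true if $S_2$ and $S_L$ are sampled independently given $S_0$. Apply Lemma \ref{threshold} conditionally on $S_0=x$ to obtain a level $l(x)$. We call the chain \textit{regular at time $0$} if steps $0,\dots,L-1$ avoid $X$ and
\[\lev(S_2)\leq l(S_0)<\lev(S_L).\]
This has probability $1-o(1)$. In that event, steps $2,\dots,L-1$ contain a unique vertex on level $l(S_0)$, which we call the \textit{mark}. Regularity and marks at other times are defined by shifting. Let $\mu_x$ be the distribution of the mark given $S_0=x$. It is a measure of total mass at most one on level $l(x)$.

\begin{lemma}\label{load}
Let $x$ be a state and $v$ a vertex. Given $S_0=x$, the probability that the chain is regular at time $0$, and that for some $i\geq1$ step $i$ contains $v$ while steps $0,\dots,i$ avoid $X$, is at most $4Lq/s$.
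\end{lemma}

\begin{proof}
By $(a)$, the steps with $i<L$ contribute at most $Lq/s$. Say that step $j$ \textit{crosses} if $\lev(S_j)\leq l(x)<\lev(S_{j+1})$. Regularity provides a crossing step $a$ with $2\leq a<L$. By $(b)$, the law of $S_a$ is at most $N/s^2$ times the stationary law. For fixed $a$, the steps with $i\geq L$ therefore contribute at most
\[\frac N{s^2}\sum_{j\geq0}\Pr[\text{step $-j$ crosses, steps $-j,\dots,0$ avoid $X$, step $0$ contains $v$}],\]
where the probabilities refer to the stationary chain. These events are disjoint, because a walk avoiding $X$ crosses at most once. By $(c)$ the expression is at most $3q/s$. Now sum over $a$.
\end{proof}

A \textit{route} is a path in $G-X$ with at least one arc, together with a set of gaps whose union contains it. The route \textit{uses} every vertex of these gaps. We say that a state $x$ is \textit{joined} to a state $y$ if there is a measure on routes, of total mass at least $0.9995$, such that

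$(i)$ the induced measure on pairs of endpoints is at most $\mu_x\times\mu_y$, and

$(ii)$ the routes using any given vertex have mass at most $1/w$.

\noindent Note that this forces $0<l(x)<l(y)$.

\begin{lemma}\label{joined}
Uniformly over even $r$ with $\ell\leq r\leq2^m\ell$, the probability that $S_0$ is not joined to $S_r$ is at most
\[o(1)+O\left(\frac{H_{r+2}-H_{r/2+1}}{\log K}\right).\]
\end{lemma}

\begin{proof}
Put $h=r/2+1$. Form a second chain $S'$ by keeping $S_i$ for $i\leq0$ and $i\geq2h$, and resampling the states in between from their conditional law given $S_0$ and $S_{2h}$. Then $S'$ has the same law as $S$. Declare \textit{success} if all of the following hold:
\begin{itemize}
\item steps $0,\dots,r+L-1$ of $S'$ avoid $X$;
\item $S'$ is regular at time $0$, $S$ is regular at time $r$, and $S'$ run backwards from time $2h$ is regular as a chain for the reverse digraph;
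\item neither of the following ratios exceeds $K$:
\[\xi=\frac{M^h(S'_h,S_{2h})}{M^{2h}(S_0,S_{2h})},\qquad\xi^*=\frac{M^h(S_0,S'_h)}{M^{2h}(S_0,S_{2h})}.\]
\end{itemize}
The first two conditions fail with probability $o(1)$. Given $S$, the ratio $\xi$ is the density of $(S'_0,\dots,S'_h)$ with respect to the unconditioned chain started at $S_0$. Thus $\mathbb E[1/\xi]\leq1$, and the negative part of $\log\xi$ has mean at most $1$. Also $\mathbb E\log\xi=H_{2h}-H_h$. By Markov's inequality,
\[\Pr[\xi>K]\leq\frac{H_{2h}-H_h+1}{\log K}.\]
The same statements hold for $\xi^*$ and the backward chain.

Let $u$ be the mark of $S'$ at time $0$, and let $u'$ be the mark of $S$ at time $r$. The vertex $u'$ lies on a step numbered at least $r+2=2h$, so it lies on $S'$ too. In the event of success we obtain a route from $u$ to $u'$ along $S'$, whose gaps we take to be those of steps $1,\dots,r+L-1$.

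Condition on $(S_0,S_r)$ and fix a vertex $v$. We bound the probability that we succeed and use $v$. Conditioning further on all of $S$, Lemma \ref{load} and the bound $\xi\leq K$ show that steps $1,\dots,h-1$ contribute at most $4KLq/s$. By time reversal, so do steps $h,\dots,r$. Since $S'_{r+2}=(Z_{r+2},Z_{r+1})$, the remaining steps travel along $Z_{r+1},\dots,Z_{r+L-1}$. By $(a)$ they contribute at most $Lq/s$. The total is at most $9KLq/s\leq1/w$.

It remains to consider the endpoints. By $(d)$,
\[I(S'_1,\dots,S'_L;S\mid S_0)=H_{2h}-H_{2h-L}\leq\frac L\ell\log N=o(1).\]
If $(S'_1,\dots,S'_L)$ were independent of $S$ given $S_0$, then $(u,u')$ would have distribution $\mu_{S_0}\times\mu_{S_r}$ given $(S_0,S_r)$. By Pinsker's inequality, the expected total variation distance from this product is $o(1)$.

Take the conditional law of the route, restricted to success. Scale it down at each pair of endpoints where it exceeds the product. The resulting measure satisfies $(i)$ and $(ii)$, and its mass falls short of one by at most $o(1)+2(H_{2h}-H_h)/\log K$ in expectation. Markov's inequality completes the proof.
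\end{proof}

\begin{proof}[Proof of Theorem \ref{channel}]
Let $I<J$ be a random dyadic pair, with binary position $a$, and put $r=(J-I)\ell$. Let $b=\lceil\sqrt{\log K}\rceil$. Except with probability at most $2^{-b}$ we have $J-I>2^{a-b}$, and then
\[H_{r+2}-H_{r/2+1}\leq H_{2^{a+1}\ell}-H_{\lfloor2^{a-b-1}\ell\rfloor}.\]
The sum of the right side over $a$ telescopes to at most $(b+2)\log N$. As $m\geq(\eta/2)\log_2n$, its mean is $O(b/\eta)=o(\log K)$. By Lemma \ref{joined}, $S_{I\ell}$ is joined to $S_{J\ell}$ with probability $1-o(1)$. Fix a trajectory for which this holds with the probability taken over $(I,J)$ alone.

Let $f(j)$ be the greatest length of a sequence $i_0<i_1<\dots<j$ along which each state $S_{i\ell}$ is joined to the next. Then $f(I)<f(J)$ with probability $1-o(1)$. By Lemma \ref{manyvalues}, $f$ takes $2^{m(1-o(1))}\geq t+1$ values. Hence there are states $x_0,\dots,x_t$, each joined to the next. Fix measures $\pi_1,\dots,\pi_t$ witnessing this.

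On level $l(x_i)$, locate $w$ nodes independently according to $\mu_{x_i}$. With the leftover probability a node is a dummy, which receives no paths and is located at any permitted vertex. For each pair of other nodes on levels $l(x_{i-1})$ and $l(x_i)$, located at $u$ and $u'$, independently choose at most one route. A route $R$ from $u$ to $u'$ is chosen with probability $\pi_i(R)/(\mu_{x_{i-1}}(u)\mu_{x_i}(u'))$. Overall, the route of a given pair of nodes has law $\pi_i$.

Partition the $w^2$ pairs of each stage into $w$ perfect matchings. Within a matching the routes are independent. By Hoeffding's inequality, more than $0.001w$ of them are missing with probability $e^{-\Omega(w)}$. At least $q^3$ of them use a given vertex $v$ with probability at most $1/(q^3)!$. The latter event depends only on the set of gaps containing $v$, and there are at most $(N+1)^{q(q+1)}$ such sets. A union bound over these sets and the $tw\leq n$ matchings shows that we obtain a channel with probability $1-o(1)$.
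\end{proof}

\section{Closing a channel into a ring}\label{closing}

In this section we prove Theorem \ref{ringexists}. We must turn the approximate linking of a channel into exact linking, and find return paths which avoid the part of the channel that we keep.

Consider a channel of width $W$, from which some paths may have been removed, with at least $0.998W^2$ paths left in each stage. We \textit{clean} it by simultaneously deleting every node which has fewer than $0.9W$ paths in one of its stages, along with the paths of these nodes. At most $0.04W$ nodes are deleted from each level, so each remaining node has at least $0.86W$ paths in each of its stages.

Given a cleaned channel and a vertex set $Y$, call a node \textit{bad} if more than $W/10$ of its paths meet $Y$, and \textit{good} otherwise.

\begin{lemma}\label{good}
There are at most $40q^3|Y|$ bad nodes. The number on level $l_i$ is at most $40q^3$ times the number of vertices of $Y$ on the levels from $l_{i-1}$ to $l_{i+1}$. If $40q^3|Y|\leq W/2$ and $j\geq i+2$, then every good node on level $l_i$ reaches every good node on level $l_j$ along channel paths avoiding $Y$.
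\end{lemma}

\begin{proof}
A vertex lies on at most $2q^3W$ paths, each with two ends. This gives both counts. In each of its stages, a good node has at least $0.76W$ paths avoiding $Y$. If at most $W/2$ nodes are bad, then a good node has a good successor along such a path. Likewise, two good nodes which are two stages apart have at least $0.52W$ common neighbors along such paths, and one of these is good.
\end{proof}

The next lemma shows that the factor $q^3$ disappears when we pass through enough stages.

\begin{lemma}\label{exact}
Consider disjoint paths running through $2q^4+2$ consecutive stages of a cleaned channel, inside the union of its paths. Suppose that there are at most $W/(80q^3)$ of them and that $W\leq n$. Then this union contains a linkage from any set $A$ of their first vertices to any equally large set $B$ of their last vertices.
\end{lemma}

\begin{proof}
Number the levels of these stages $l_0,l_1,\dots$, and let $|Y|<|A|$. We claim that one of the given paths starting in $A$ arrives at a good node within $q^4$ stages, before meeting $Y$.

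Suppose not, and let $z_i$ be the number of vertices of $Y$ above level $l_{3i}$. For $3i+3\leq q^4$, at least $|A|-(|Y|-z_{i+1})\geq z_{i+1}+1$ of the paths from $A$ avoid $Y$ up to level $l_{3i+3}$. They pass through distinct bad nodes on level $l_{3i+2}$. By Lemma \ref{good},
\[z_{i+1}+1\leq40q^3(z_i-z_{i+1}).\]
It follows that $z_0+1\geq(1+1/(40q^3))^{\lfloor q^4/3\rfloor}>n$, a contradiction.

Symmetrically, a good node in the last $q^4$ stages reaches $B$ while avoiding $Y$. By Lemma \ref{good}, $Y$ does not separate $A$ from $B$, and Menger's theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ringexists}]
We may assume that $G$ is layered and has no $k$ disjoint cycles. Put $W=q^{20}w$ and $F=q^7w$. By Theorem \ref{channel}, applied with $\eta/2$, there is a channel of width $W$ consisting of $4q$ consecutive \textit{blocks} of $t(2q^4+2)$ stages each. Let $\mathcal K$ be the result of cleaning it. The nodes on each extreme level of $\mathcal K$ occupy at least $W/(2q^3)$ vertices. Lemma \ref{walks} gives $F$ walks from nodes on the last level to nodes on the first.

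A \textit{segment} is a part of one of these walks which ascends from the bottom level of a block to its top level. Each walk has at most $q+1$ segments in each block. Process all segments in turn. If a segment meets at least $W$ paths of $\mathcal K$ in its block which have not yet been discarded, call it a \textit{contact}, assign $W$ of these paths to it, and discard them. Otherwise discard all paths of $\mathcal K$ in its block which it meets. In each block we discard at most $F(q+1)W\leq0.001W^2$ paths.

Remove the discarded paths from the original channel and clean the result, obtaining $\mathcal K'$. Every path of $\mathcal K'$ is an undiscarded path of $\mathcal K$. Hence a segment which is not a contact meets no path of $\mathcal K'$ in its block.

For each walk, list the block numbers of its contacts in order, preceded by $4q+1$ for its start and followed by $0$ for its end. This list can decrease only when the walk visits $X$, hence at most $q$ times. So some entry exceeds the next by at least $4$. Choose a block whose number lies between these two entries and differs from each by at least $2$. At least $F/(4q)=q^6w/4$ walks choose the same block, which we call $\beta$. The part of such a walk between its two entries meets no path of $\mathcal K'$ in $\beta$.

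Let $U'$ be the union of the paths of $\mathcal K'$ in $\beta$, and let $U^\circ$ be the set of its vertices strictly between the extreme levels of $\beta$. By Lemma \ref{good} and Menger's theorem, $U'$ contains $q^4w$ disjoint paths from the bottom of $\beta$ to the top. Let $A_j$ be the set of their vertices after $j(2q^4+2)$ stages, for $0\leq j\leq t$. By Lemma \ref{exact}, these sets satisfy condition $(i)$ in the definition of a ring.

We claim that no set $Y$ with $|Y|<w$ separates $A_t$ from $A_0$ in $G-U^\circ$. Take good and bad nodes with respect to $\mathcal K$ and $Y$. There are fewer than $40q^3w$ bad nodes, so both $A_t$ and $A_0$ contain the location of a good node. Call a contact \textit{live} if one of its assigned paths avoids $Y$ and has two good ends. At most $82q^3wW$ paths meet $Y$ or have a bad end, so at most $82q^3w$ contacts are not live. At most $(q+1)(w+40q^3w)$ walks meet $Y$ or the location of a bad node. Thus one of the walks which chose $\beta$ avoids $Y$, starts and ends at good nodes, and has only live contacts.

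Using Lemma \ref{good}, travel in $\mathcal K-Y$ from a good node in $A_t$ to the first of the two entries of this walk. If that entry is a contact, we reach it along one of its assigned paths. Follow the walk to the second entry, and in the same way travel from there to a good node in $A_0$. The first and last parts of this journey avoid the levels of $U^\circ$, and the middle part avoids $U'$. This proves the claim.

Menger's theorem now gives $w$ disjoint paths from $A_t$ to $A_0$ in $G-U^\circ$, with no internal vertex in $A_0\cup A_t$. Replace $A_t$ and $A_0$ by the sets of their ends, and each other $A_j$ by any subset of size $w$. With $U=U'[U^\circ\cup A_0\cup A_t]$, we have a ring.
\end{proof}

\section{Reversed moves and sorting}

In this section we prove Theorem \ref{ringcycles}. Fix a ring of width $w=10^6k^2$, and a linkage from $A_{j-1}$ to $A_j$ in each window. Their concatenation consists of $w$ paths, which we call \textit{lanes}. We identify each $A_j$ with the set of lanes.

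A \textit{placement} is an injection $p$ from the set of tokens $\{1,\dots,k\}$ to the set of lanes. A \textit{move} in a window is a linkage in that window which carries one placement to another. The \textit{distance} between two placements, in a given window, is the least number of moves and reversed moves of that window leading from one to the other. Put $J=2400k\lceil\log_2k\rceil$. We call the window \textit{mixing} if, for some placement $p$, each $p\circ\pi$ with $\pi$ in the symmetric group $\mathfrak S_k$ is within distance $J$ of $p$.

A sequence of moves and reversed moves in one window does not correspond to paths in $G$. Nevertheless, many mixing windows in a row do yield the paths we need.

\begin{lemma}\label{growth}
There is a constant $C'$ such that, if the ring has at least $C'Jk\log k$ consecutive mixing windows, then $G$ has $k$ disjoint cycles.
\end{lemma}

\begin{proof}
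Fix a placement at the start of a run of mixing windows. For a set $S$ of $k$ lanes, let $R_j(S)$ be the set of placements with image $S$ which can be reached by one move in each of the first $j$ windows. Let $r_j=\max_S|R_j(S)|$. Any set of $k$ lanes can be linked to any other, and tokens may always stay on their lanes. Hence
\[R_{j-1}(S)\subset R_j(S),\qquad r_{j-2}\leq|R_{j-1}(S)|\leq|R_j(S)|\leq r_j.\]
Since $1\leq r_j\leq k!$, there is a $j=O(Jk\log k)$ with $r_j\leq(1+1/(4J))r_{j-2}$.

For a placement $p$ with image $S$, let $T(p)=\{\sigma\in\mathfrak S_k:p\circ\sigma\in R_{j-1}(S)\}$. Suppose that a move in window $j$ carries $p$ to $p'$, with image $S'$. Then $T(p)$ and $T(p')$ both have size at least $r_{j-2}$, and both lie in $\{\sigma:p'\circ\sigma\in R_j(S')\}$. Thus
\[|T(p)\,\triangle\,T(p')|\leq\frac{r_{j-2}}{2J}.\]
This bound is symmetric in $p$ and $p'$, so it applies to reversed moves as well.

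Take $p$ as in the definition of mixing, and put $T=T(p)$. As $T(p\circ\pi)=\pi^{-1}T$, we obtain $|T\cap\pi^{-1}T|\geq3|T|/4$ for every $\pi$. The mean of the left side is $|T|^2/k!$, so $|T|\geq3k!/4$. Therefore, after $O(Jk\log k)$ mixing windows and at all later times, more than half of the placements on any prescribed set can be reached.

Choose $k$ return paths, and let the $i$th lead from lane $p_2(i)$ in $A_t$ to lane $p_0(i)$ in $A_0$. Let $p_1$ be any placement in the middle of the mixing run. We can travel from $p_0$ to $p_1\circ\sigma$ for more than half of all $\sigma$, and from $p_1$ to $p_2\circ\sigma^{-1}$ for more than half of all $\sigma$. A common $\sigma$ gives a linkage carrying $p_0$ to $p_2$. It closes the $k$ return paths into $k$ disjoint cycles.
\end{proof}

We now fix one window. Let $\cL$ be a set of lanes, and consider only placements on $\cL$. Given a matching on $\cL$ and a placement with exactly one token on each matched pair, we may \textit{slide} each of these tokens to the other lane of its pair. We say that the matching has \textit{cost at most $d$} if the new placement is always within distance $d$ of the old one.

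A \textit{bridge} for $\cL$ is a path in the window from one lane of $\cL$ to another, with no internal vertex on a lane of $\cL$. A matching whose pairs are joined by pairwise disjoint bridges has cost at most $2$. Indeed, one move performs all slides in the direction of the bridges, and one reversed move performs the others.

A \textit{yard} is a tree on a set of lanes, with a distinguished path called its \textit{spine}, such that

$(i)$ every matching in the tree has cost at most $6$,

$(ii)$ rooted at one end of the spine, the tree has depth at most $200k$, and

$(iii)$ there are at least $k$ vertices off the spine, and they are all attached to the spine at distance at least $2k$ from both of its ends.

\noindent The \textit{home positions} are the spine vertices of depth $0,2,\dots,2k-2$.

\begin{algorithm}\label{shunt}
Shunting
\end{algorithm}

\noindent\textbf{Input:} A yard, a placement on its home positions, and a set $S$ of tokens.

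\noindent\textbf{Output:} A sequence of at most $2400k$ moves and reversed moves which brings $S$ to the first $|S|$ home positions and the other tokens to the rest, preserving the order within each class.

\bigskip

Let $Z_1$ be a set of $|S|$ vertices off the spine, and let $Z_2$ be the last $k-|S|$ vertices of the spine. Order each by depth, breaking ties arbitrarily. Assign targets in $Z_1$ to the tokens of $S$ and targets in $Z_2$ to the others, preserving order. In each round, slide every token which has not reached its target one edge towards it. When all have arrived, perform in reverse the same procedure for tokens sent to $Z_1$ from the first $|S|$ home positions.

\bigskip
\textbf{Correctness:} Every home position is an ancestor of every target, so tokens only descend. The depths of the moving tokens always differ by at least two, so the edges used in a round form a matching. Suppose that a token has to pass through the target $z$ of another. Its own target is then a descendant of $z$, and so lies in the same set $Z_i$ as $z$. It therefore started deeper, and has left $z$ before the other token arrives. Thus all slides are legal. There are at most $400k$ rounds, each of cost at most $6$.

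\bigskip

Radix sort produces any permutation with $\lceil\log_2k\rceil$ applications of Algorithm \ref{shunt}. Hence a window with a yard is mixing. The next two lemmas describe the windows which are not.

\begin{lemma}\label{line}
If the window is not mixing, then there is a linearly ordered set of at least $w/4$ lanes with the following property: for every subset $\cL$, every matching whose pairs are consecutive in $\cL$ has cost at most $2$.
\end{lemma}

\begin{proof}
Choose a root lane, and an out-arborescence spanning all vertices of the window reachable from its first vertex. Every lane contains a reachable vertex. For each other lane $b$, follow the arborescence backwards from the first reachable vertex of $b$ until it meets a lane. We call this lane the parent of $b$, and we obtain a bridge from it to $b$. The first reachable vertex of the parent is on a lower level than that of $b$, so this defines a rooted tree $T$ on the lanes.

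Two of these bridges which share an internal vertex start at the same vertex. Hence every matching in $T$ has cost at most $2$. Moreover, along a descending path of $T$, the bridges and intervening pieces of lanes form a path in the window. This path meets only the lanes of the descending path.

Suppose that $T$ has $k+1$ childless vertices, and place the tokens on $k$ of them. A token can be taken to the vacant one by a reversed move to the root followed by a move. A transposition then needs at most six moves and reversed moves, so the window is mixing. Thus $T$ has at most $k+1$ leaves, counting the root if it is one.

Let $P$ be a longest path in $T$. If some vertex has distance at least $2k$ from $P$, then it is attached to $P$ at distance at least $2k$ from both ends, and we find a yard. Otherwise $P$ has at least $w-2k(k+1)\geq w/2$ vertices. It contains a descending path with at least $w/4$ vertices, and we take these lanes in their order. For any subset $\cL$, the corresponding path in the window contains bridges between the consecutive members of $\cL$. These bridges are disjoint for disjoint pairs.
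\end{proof}

Consider lanes numbered consecutively, and a collection of pairs $\{a,b\}$ with $b\geq a+2$, called \textit{chords}. A chord has \textit{length} $b-a$ and \textit{interval} $[a,b]$, and it \textit{covers} the lanes strictly between $a$ and $b$. Given an interval $I$ of lanes, a chord with both ends in $I$ is \textit{inner}. An inner chord is \textit{maximal} if its interval is contained in that of no other inner chord. A \textit{neck} is a lane of $I$ covered by no inner chord.

\begin{lemma}\label{necks}
Suppose that the window is not mixing, that $|I|\geq100k$, and that there are at least $2k$ lanes on each side of $I$. Suppose that matchings of consecutive lanes have cost at most $2$. Suppose also that each single chord, and each family of maximal inner chords with disjoint intervals, has cost at most $4$. Then every chord with an end in $I$ has length at most $3k$, and at least $0.9|I|$ lanes are necks.
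\end{lemma}

\begin{proof}
Let $\{a,b\}$ be a chord with $a\in I$ and $|b-a|>3k$. Take the lanes from $a-2k$ to $a+2k$ as a spine, and use the chord to attach $b$ and the next $k-1$ lanes towards $a$. This is a yard, a contradiction.

Now suppose that more than $|I|/10$ lanes are covered by inner chords. Choose a minimal family of maximal inner chords covering them, with intervals $[a_i,b_i]$ ordered from left to right. Minimality gives $b_i\leq a_{i+2}<a_{i+3}$. By taking every third chord, we find a family with disjoint intervals which covers at least $|I|/30$ lanes. Divide $I$ into at most $|I|/(50k)$ intervals of at most $100k$ lanes. The chords of our family whose left ends lie in a suitable one of these intervals cover at least $k$ lanes.

Form a spine which starts $2k$ lanes before the first of these chords, ends $2k$ lanes after the last, and uses each chord to skip the lanes it covers. Attach each skipped run of lanes, as a path, at the left end of its chord. This is again a yard.
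\end{proof}

We apply Lemma \ref{necks} twice. The first application gives a strip which can be crossed without touching the lanes on either side. The second shows that a linkage in this strip nearly preserves order.

\begin{lemma}\label{flat}
If a window other than the first and last is not mixing, then $G$ has $k$ disjoint cycles.
\end{lemma}

\begin{proof}
Number the lanes given by Lemma \ref{line} as $\cL=\{1,\dots,N\}$, where $N\geq w/4$. Put $u=100k$ and $I=[u+1,N-u]$, and call the other $2u$ lanes of $\cL$ the \textit{margin}. Let the chords be the nonconsecutive pairs joined, in either direction, by a bridge for $\cL$.

Suppose that bridges for two maximal inner chords, with intervals $[a,b]$ and $[a',b']$ where $b<a'$, intersect. Switching from one to the other at a common vertex gives a bridge between $a$ and one of $a'$ and $b'$. This contradicts maximality. So such bridges are disjoint, and Lemma \ref{necks} applies.

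Let the \textit{strip} be the window with the margin lanes deleted. Link the first vertices of the $2u$ central lanes to the last vertices of the margin lanes. The last lane of $\cL$ which such a path visits before it meets the margin is within $3k$ of the margin. Stop the path there. We obtain $2u$ disjoint paths in the strip, and at least $u$ of them end on the same side. Reversing the numbering if necessary, we assume it is the right side.

A path in the strip cannot get past a neck without meeting it. There are at least $2u^2$ necks to the right of the central lanes and more than $3k$ from the margin, since $N\geq25u^2$. Let $N_1$ be the first $u^2$ of them and $N_2$ the next $u^2$. For $a\in N_1$ and $b\in N_2$, each of our $u$ paths meets $a$ and later meets $b$. Given $u$ lanes in $N_1$ and $u$ lanes in $N_2$, a set of fewer than $u$ vertices misses one lane of each kind and one of these paths. By Menger's theorem, any $u$ lanes of $N_1$ can be linked to any $u$ lanes of $N_2$ inside the strip.

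Using the later windows, $u^2$ return paths, and the earlier windows, link the last vertices of $N_2$ in our window to the first vertices of $N_1$. This gives a bijection $\rho:N_2\to N_1$. By the Erd\H{o}s--Szekeres theorem, $\rho$ is monotone on a set $T_2\subset N_2$ of size $u$. Let $T_1=\rho(T_2)$, and let $g:T_1\to T_2$ be the bijection given by a linkage in the strip. Adding the margin lanes to this linkage extends $g$ by the identity on the margin.

Now let $\cL_i$ be the union of $T_i$ and the margin. Renumber each $\cL_i$ consecutively so that $T_i=\{1,\dots,u\}$, and note that $g(0)=0$ and $g(u+1)=u+1$. On $\cL_1$, define new chords to be the nonconsecutive pairs whose images under $g$ are consecutive. Every matching of these chords has cost at most $4$: apply $g$, slide in $\cL_2$, and reverse $g$. Lemma \ref{necks}, with the interval $[0,u+1]$, shows that at least $0.8u$ members of $T_1$ are necks for the new chords.

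If $i$ is such a neck, the sequence $g^{-1}(0),g^{-1}(1),\dots,g^{-1}(u+1)$ runs from $0$ to $u+1$ without jumping over $i$. The terms before $i$ are therefore exactly the smaller numbers, and $g(i)=i$. In this numbering $\rho$ is either $i\mapsto i$ or $i\mapsto u+1-i$. In the first case $\rho\circ g$ has at least $0.8u$ fixed points. In the second it has at least $0.3u$ cycles of length two. The cycles of this permutation correspond to disjoint cycles in $G$, and there are at least $k$ of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ringcycles}]
If all windows other than the first and last are mixing, apply Lemma \ref{growth}, noting that $Jk\log k=O(k^2\log^2k)$. Otherwise apply Lemma \ref{flat}.
\end{proof}

\section{The packing theorem and the Baker--Norine rank}

In this section we combine the two theorems on rings, and then return to partial orientations.

\begin{proof}[Proof of Theorem \ref{main}]
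Let $\gamma=5+\varepsilon$. We must bound $\tau(G)/\nu(G)^\gamma$ over digraphs with a cycle. We may assume that $G$ maximizes this ratio among its induced subdigraphs with a cycle. By Lemma \ref{robust}, it has a robust feedback vertex set of size $n=\tau(G)$. Put
\[k=\lceil n^{1/\gamma}\rceil,\qquad w=10^6k^2,\qquad t=\lceil Ck^2\log^2k\rceil,\qquad\eta=\frac{\varepsilon}{2\gamma}.\]
If $n$ exceeds some $n_0(\varepsilon)$, then $kwt\leq n^{1-\eta}$, and Theorems \ref{ringexists} and \ref{ringcycles} give $\nu(G)\geq k$. The ratio is then at most $1$. Otherwise it is at most $n_0(\varepsilon)$.
\end{proof}

\begin{corollary}\label{arcs}
A digraph with at most $k$ pairwise arc-disjoint cycles can be made acyclic by deleting at most $C_\varepsilon k^{5+\varepsilon}$ arcs.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to the line digraph. Its cycles are the closed trails of the original digraph, and every closed trail contains a cycle.
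\end{proof}

Let $\cO$ be a partial orientation of a connected loopless multigraph, and let $D_{\cO}$ be the divisor with $D_{\cO}(v)=\mathrm{indeg}_{\cO}(v)-1$. Its Baker--Norine rank $r(D_{\cO})$ is one less than the least degree of an effective divisor $E$ such that $D_{\cO}-E$ is not linearly equivalent to an effective divisor. We obtain the following quantitative form of Backman's observation \cite[Section 5]{Bac}.

\begin{corollary}
If $\cO$ has at most $k$ pairwise edge-disjoint directed cycles, then $r(D_{\cO})+1\leq C_\varepsilon k^{5+\varepsilon}$.
\end{corollary}

\begin{proof}
By Corollary \ref{arcs}, we can unorient at most $C_\varepsilon k^{5+\varepsilon}$ edges to obtain an acyclic partial orientation $\cO'$. The divisor $D_{\cO}-D_{\cO'}$ is effective, and its degree is the number of these edges. The divisor of an acyclic partial orientation is not linearly equivalent to an effective divisor \cite[Section 4]{Bac}, and the result follows.
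\end{proof}

\end{document}
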